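\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,cite}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\artanh}{\operatorname{artanh}}
\renewcommand{\epsilon}{\varepsilon}

\title[Metastability with memory]{Metastability with memory: The
Eyring--Kramers law and the $\Gamma$-expansion of the level two rate
functional for Glauber dynamics beyond mean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the Glauber dynamics of $N$ spins at a fixed temperature. Assume
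that the energy is the sum of a rapidly mixing interaction and of a
ferromagnetic interaction of finite rank. We prove that the exponentially
small eigenvalues of the generator agree, up to a factor $1+o(1)$, with
those of an explicit finite chain, and that the level two large deviations
rate functional has the same $\Gamma$-expansion as that chain. The order
parameter need not be approximately Markovian, and the prefactor of the
rates depends on its whole time autocorrelation. As an application, we
obtain the relaxation and mixing times of the Ising model on the random
$d$-regular graph, up to a factor $1+o(1)$, for $d\ge 18$ and
$\beta_c<\beta<1/(4\sqrt{d-1})$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a Gibbs measure $\mu_N$ on $\{-1,1\}^N$, and denote by $I_N$ the level
two large deviations rate functional \cite{dv} of its Glauber dynamics. For
chains on a fixed finite set, \cite{bgl,l} show that this functional splits,
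in the sense of $\Gamma$-convergence, as
\begin{equation}
\label{exp}
I_N \;=\; \sum_{p} \frac 1{\theta^{(p)}_N}\; I^{(p)}\;,
\end{equation}
where the speeds $\theta^{(p)}_N$ are the metastable time-scales. Landim
\cite{l} conjectures that \eqref{exp} survives when the state space grows.
This has been confirmed for random walks in a potential field \cite{lms},
for zero-range processes on a fixed set \cite{choi}, and for several
diffusions \cite{gm,llm,lm,ks}. In these models the dimension is fixed.

For spin systems at a fixed temperature, the obstacle is more basic. A
$\Gamma$-limit requires the time-scale up to a factor $1+o(1)$, that is, an
Eyring--Kramers law. Such laws are known for mean-field models
\cite{begk,bbi,bh}, in which finitely many block magnetisations evolve,
exactly or approximately, as a Markov chain. For dense random couplings, the
transition time has been compared with the mean-field one up to polynomial
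or bounded factors \cite{hj,bmp,bhmps}. On random regular graphs, the
results concern the limit $\beta\to\infty$ \cite{do}, the exponential order
of the mixing time \cite{chk}, and the relaxation within a phase
\cite{gs,gpy}. On a graph of bounded degree, there is no reason for the
magnetisation to be Markovian: it moves on the same time-scale as the local
correlations which drive it.

We prove in this article an Eyring--Kramers law, and the expansion
\eqref{exp}, for a class which includes such models. Suppose that
\begin{equation}
\label{mu}
\mu_N(\sigma)\;=\;\frac 1{Z_N}\,
\exp\Big\{U(\sigma)+\frac{|M(\sigma)|^2}{2N}\Big\}\;,\qquad
M(\sigma)=\sum_{i=1}^N a_i\,\sigma_i\in\bb R^k\;,
\end{equation}
and that the \emph{background} measures $\nu_t\propto\exp\{U+t\cdot M\}$,
$t\in\bb R^k$, mix rapidly. The interaction $U$ need not be small. On a
regular expander, for instance, $M$ carries the top eigenvector of the
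adjacency matrix and $U$ the rest of the spectrum.

The measure $\mu_N$ is a mixture of the measures $\nu_t$, with weights
$e^{-NF_N(t)}$ for a free energy $F_N$ on $\bb R^k$. The wells and the
saddles are read from $F_N$. To find the speed at which a saddle is crossed,
suppose that $M/N$ departs from it as $e^{\lambda r}$, where $r$ is the
time. The quadratic term in \eqref{mu} turns this displacement into a field
acting on the background. The background responds with a delay, through a
dynamic susceptibility matrix $\chi_N(\lambda)$. The displacement reproduces
itself when $\chi_N(\lambda)$ has the eigenvalue $1$. This selects a number
$\lambda_N>0$, and suggests that a well $x$ is left through a saddle $z$ at
rate
\begin{equation}
\label{ek}
\frac{\lambda_N}{2\pi}\,
\sqrt{\frac{\det\nabla^2F_N(x)}{|\det\nabla^2F_N(z)|}}\;
e^{-N[F_N(z)-F_N(x)]}\;.
\end{equation}
Theorems \ref{mt1} and \ref{mt2} establish \eqref{ek} at all the metastable
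time-scales. Theorem \ref{mt3} applies it to random regular graphs, to
Erd\H os--R\'enyi graphs, and to lattice ferromagnets with an added
mean-field term. We know of no earlier asymptotic equivalent for the
relaxation time of the Ising model on a graph of bounded degree at a fixed
low temperature.

The equation for $\lambda_N$ is the analogue of the one found by Grote and
Hynes \cite{gh} for a particle subject to friction with memory. For
independent background spins, an equation of this type appears in
\cite{bbi}. The Gaussian decomposition of $\mu_N$ is classical, and has been
used to bound spectral gaps in \cite{bb,klr,klv}. Error-function profiles at
a saddle are standard \cite{bh}, and resolvents as correctors go back to
\cite{kv}. Our contribution is to use a resolvent of the background dynamics
as the reaction coordinate, and to show, through identity \eqref{flux} below,
that this coordinate is asymptotically optimal.

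The argument has limits. It uses reversibility, it requires the background
to be in a high-temperature regime, and it excludes couplings which are not
absolutely summable, such as those of the Sherrington--Kirkpatrick model. We
do not examine the terms of \eqref{exp} with subexponential speed.

\section{Notation and Results}
\label{sec2}

For $\sigma\in\{-1,1\}^N$, let $\sigma^i$ be the configuration with the
$i$-th spin flipped. Set $T_iG(\sigma)=G(\sigma^i)$ and $\nabla_i=T_i-1$,
and define
\[
\begin{gathered}
{[G]_1}=\max_i\|\nabla_iG\|_\infty\;,\qquad
[G]_2=\max_i\sum_j\|\nabla_i\nabla_jG\|_\infty\;,\\
[G]_3=\max_i\sum_{j,l}\|\nabla_i\nabla_j\nabla_lG\|_\infty\;.
\end{gathered}
\]
As $\nabla_i\nabla_i=-2\nabla_i$, we have $[G]_1\le[G]_2\le[G]_3$.

Fix a $C^2$ function $c\colon\bb R\to(0,\infty)$ with $c(r)=e^rc(-r)$, such
as the heat-bath rate $1/(1+e^{-r})$. Fix $k\ge1$, and let $\mu_N$ be given
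by \eqref{mu}. The function $U$ and the vectors $a_i\in\bb R^k$ may depend on
$N$. The Glauber dynamics has generator
\[
\ms L_Nf\;=\;\sum_{i=1}^N c(\nabla_i\log\mu_N)\,\nabla_if\;.
\]
Denote by $0=\gamma_1<\gamma_2\le\cdots$ the eigenvalues of $-\ms L_N$.

For $t\in\bb R^k$, let $U_t=U+t\cdot M$, and let $\nu_t$ be the probability
measure proportional to $e^{U_t}$. Write $E_t$, $\Var_t$, $\Cov_t$ for the
corresponding averages, and $L_t=\sum_ic(\nabla_iU_t)\nabla_i$ for the
background generator. The free energy is
\[
F_N(t)\;=\;\frac{|t|^2}2-\frac1N\log\sum_\sigma e^{U_t(\sigma)}\;.
\]
Thus $\nabla F_N(t)=t-E_t[M]/N$ and $\nabla^2F_N(t)=I-\Cov_t(M)/N$.

\subsection*{Main assumptions}

\begin{itemize}
\item[(H1)] There is a constant $K$ such that $[U]_3\le K$ and $|a_i|\le K$
for all $i$ and $N$.
\item[(H2)] The spectral gap of $L_t$ is bounded away from $0$, uniformly in
$N$ and locally uniformly in $t$.
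\item[(H3)] $F_N$ converges pointwise to a function $F$ which has at least
two local minima, and whose critical points are non-degenerate.
\end{itemize}

By Lemma \ref{c2}, under (H1) and (H2) pointwise convergence implies locally
uniform convergence in $C^2$, so that (H3) makes sense. The function $F$ is
coercive, and its critical points lie in $\bb B=\{|t|\le K\}$. Each critical
point $z$ of $F$ is the limit of a unique nearby critical point $z_N$ of
$F_N$.

For $U=\frac12\langle\sigma,J\sigma\rangle+\langle h,\sigma\rangle$, the bound
on $U$ in (H1) holds if $|h_i|+\sum_j|J_{ij}|$ is bounded. Condition (H2)
is then provided by either of the following results, both valid for every
external field.

\begin{itemize}
\item[(G1)] If the spectrum of $J$ lies in an interval of length $1-\delta$,
the heat-bath dynamics has spectral gap at least $\delta$ \cite{ekz}.
\item[(G2)] If $J$ is ferromagnetic, with bounded spectral radius and bounded
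zero-field susceptibility, the logarithmic Sobolev constant is bounded below
uniformly in $N$ \cite{bd}.
\end{itemize}

\subsection*{The reduced chain}

Let $\ms X$ be the set of local minima of $F$, and $\ms S$ the set of its
\emph{saddles}, that is, its critical points of index $1$. Fix $z\in\ms S$,
and let $(\sigma_r)_{r\ge0}$ be the stationary chain generated by $L_{z_N}$.
Define the symmetric $k\times k$ matrix
\begin{equation}
\label{chi}
\chi_N(\lambda)=\frac1N\Big\{\Cov_{z_N}(M)-\lambda\int_0^\infty
e^{-\lambda r}\Cov\big(M(\sigma_0),M(\sigma_r)\big)\,dr\Big\}\;.
\end{equation}
By Lemma \ref{root}, for large $N$ there is a unique $\lambda_N(z)>0$ at which
the largest eigenvalue of $\chi_N$ equals $1$. It stays bounded away from $0$
and $\infty$. For $x\in\ms X$ and $z\in\ms S$, set
\[
p_N(x)=\frac{e^{-NF_N(x_N)}}{\sqrt{\det\nabla^2F_N(x_N)}}\;,\qquad
\kappa_N(z)=\frac{\lambda_N(z)}{2\pi}\,
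\frac{e^{-NF_N(z_N)}}{\sqrt{|\det\nabla^2F_N(z_N)|}}\;.
\]

Near a saddle $z$, the set $\{F<F(z)\}$ has two sides. For each side, choose
any local minimum in the connected component of $\{F<F(z)\}$ which contains
it. Call these points $x^+(z)$ and $x^-(z)$; they may coincide. For
$u\colon\ms X\to\bb R$, let $\Delta_zu=u(x^+(z))-u(x^-(z))$ and
\[
\bb D(u)=\sum_{z\in\ms S}\kappa_N(z)\,(\Delta_zu)^2\;,\qquad
\|u\|_p^2=\sum_{x\in\ms X}p_N(x)\,u(x)^2\;.
\]
The \emph{reduced chain} is the reversible chain on $\ms X$ associated with
these two forms. Each saddle $z$ contributes $\kappa_N(z)/p_N(x^\pm)$ to the
jump rate from $x^\pm$ to $x^\mp$, in agreement with \eqref{ek}. The chain is
irreducible, because components of sublevel sets merge only at saddles, and
its rates are exponentially small. Denote by
$0=\widehat\gamma_1<\widehat\gamma_2\le\dots\le\widehat\gamma_{|\ms X|}$ the
eigenvalues of minus its generator.

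\begin{theorem}
\label{mt1}
Assume {\rm(H1)--(H3)}. Then
\[
\lim_{N\to\infty}\frac{\gamma_j}{\widehat\gamma_j}=1\quad
\text{for } 2\le j\le|\ms X|\;,\qquad
\liminf_{N\to\infty}\frac1N\log\gamma_{|\ms X|+1}\ge0\;.
\]
\end{theorem}

\subsection*{The $\Gamma$-expansion}

Since the dynamics is reversible, its rate functional is
$I_N(f^2\mu_N)=E_{\mu_N}[f(-\ms L_N)f]$ for $f\ge0$ \cite{dv}. Let
$\ms P(\bb B)$ be the set of probability measures on $\bb B$, with the weak
topology. For $\omega\in\ms P(\bb B)$, let $\ms I_N(\omega)$ be the infimum of
$I_N$ over the probability measures under which $M/N$ has law $\omega$. This
is the rate functional of the empirical measure of $M/N$. The rate functional
of the reduced chain is $\bb I_N(\omega)=\bb D(\sqrt{\omega/p_N})$ if $\omega$
is supported in $\ms X$, and $+\infty$ otherwise.

\begin{theorem}
\label{mt2}
Assume {\rm(H1)--(H3)}, and let $\liminf_NN^{-1}\log\theta_N>0$. Then
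$\theta_N\ms I_N$ and $\theta_N\bb I_N$ have the same $\Gamma$-liminf and the
same $\Gamma$-limsup.
\end{theorem}

The main assumption of \cite{l} asks that the ratio of any two monomials of
the same degree in the positive jump rates have a limit in $[0,\infty]$. These
are countably many conditions, so they always hold along a subsequence. Under
this assumption, speed up the reduced chain so that its largest rate is $1$.
Proposition 2.1 and Theorem 2.3 of \cite{l} then provide speeds
$\theta_N^{(0)}\ll\dots\ll\theta_N^{(\mathfrak q)}$ such that
$\theta^{(p)}_N\bb I_N$ $\Gamma$-converges to a functional $\ms I^{(p)}$. The
latter is the lift of the rate functional of the limiting chain at the $p$-th
time-scale. As $\theta^{(0)}_N$ is exponentially large, Theorem \ref{mt2}
gives \eqref{exp}.

\begin{corollary}
\label{cor}
Assume {\rm(H1)--(H3)}. Along any subsequence on which the reduced chain
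satisfies the assumption above, $\theta^{(p)}_N\ms I_N$ $\Gamma$-converges to
$\ms I^{(p)}$ for $0\le p\le\mathfrak q$.
\end{corollary}

\subsection*{Three examples}

Let $k=1$ and $a_i=\sqrt B$. In each case below, $U$ is determined by $\mu_N$
through \eqref{mu}.

\begin{itemize}
\item[(a)] $\mu_N\propto\exp\{\beta\sum_{i\sim j}\sigma_i\sigma_j\}$ is the
Ising model on the random $d$-regular graph, $B=\beta d$, and
\[
\beta_c:=\artanh\frac1{d-1}\;<\;\beta\;<\;\frac1{4\sqrt{d-1}}\;.
\]
This interval is non-empty for $d\ge18$. Limits are taken in probability.

\item[(b)] $\mu_N\propto\exp\{\frac12\langle\sigma,W\sigma\rangle\}$, where
$W$ is symmetric and $\sum_j|W_{ij}|$ is bounded. Moreover, $B>1$ and the
operator norm of $W-(B/N)\mb 1\mb 1^T$ is at most a small constant
$\delta(B)$. This covers all sufficiently good regular expanders, and
Erd\H os--R\'enyi graphs with mean degree $\gg\log N$.

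\item[(c)] $U=\beta\sum_{i\sim j}\sigma_i\sigma_j$ on a discrete torus of any
dimension, $\beta\ge0$ is below the critical value of the lattice, and
$\liminf_N\Var_0(M)/N>1$.
\end{itemize}

Denote by $t_{\rm mix}(\epsilon)$ the total variation mixing time from the
worst initial configuration.

\begin{theorem}
\label{mt3}
In cases {\rm(a)--(c)}, for large $N$, $F_N$ has exactly three critical
points $0$, $\pm t_N$. For $0<\epsilon<1/2$,
\[
\begin{gathered}
\gamma_2=(1+o(1))\,\frac{\lambda_N(0)}{\pi}
\sqrt{\frac{F_N''(t_N)}{|F_N''(0)|}}\;e^{-N[F_N(0)-F_N(t_N)]}\;,\\
t_{\rm mix}(\epsilon)=\frac{1+o(1)}{\gamma_2}\,\log\frac1{2\epsilon}\;.
\end{gathered}
\]
In case {\rm(a)}, let $\phi(\eta)=\artanh(\tanh\beta\,\tanh\eta)$ and
$X(\eta)=\tanh(\eta+\phi(\eta))$, and let $\eta_*$ be the positive solution of
$\eta=(d-1)\phi(\eta)$. Then
\begin{equation}
\label{bethe}
F_N(0)-F_N(t_N)\;\longrightarrow\;
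\int_0^{\eta_*}\big[(d-1)\phi(\eta)-\eta\big]\,X'(\eta)\,d\eta\;.
\end{equation}
\end{theorem}

The barrier $N[F_N(0)-F_N(t_N)]$ is a static quantity of the given graph,
and it is kept at finite $N$ in the formula for $\gamma_2$. Its leading order
\eqref{bethe} is the Bethe prediction; see \cite{gpy} for the free energy at
fixed magnetisation in a wider range of temperatures. For the Curie--Weiss
model with heat-bath rates, $\chi_N(\lambda)=B/(1+\lambda)$ at $t=0$, and one
recovers the classical value $\lambda_N=B-1$.

\subsection*{Organisation of the paper}

Section \ref{sec3} collects the estimates on the background dynamics. In
Section \ref{sec4} we construct the reaction coordinate. Section \ref{sec5}
compares the Dirichlet form with that of the reduced chain, and Section
\ref{sec6} deduces Theorems \ref{mt1} and \ref{mt2}. The examples are treated
in the appendix.

\section{The background dynamics}
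\label{sec3}

From now on, $t$ and $t'$ range over a fixed, sufficiently large ball. The
positive constants $C$ and $c_0$ do not depend on $N$, $t$ or $t'$, and may
change from line to line. Let
\[
\Gamma_t(f,g)=\frac12\sum_ic(\nabla_iU_t)\,\nabla_if\,\nabla_ig\;,\qquad
D_t(f,g)=E_t\Gamma_t(f,g)=-E_t[fL_tg]\;.
\]
Define $\Gamma$ in the same way with the rates of $\ms L_N$. We write
$\Gamma_t(f)=\Gamma_t(f,f)$, and similarly for $D_t$ and $\Gamma$. By (H1),
all the rates are bounded away from $0$ and $\infty$.

\begin{lemma}
\label{lip}
Let $Y$, $G$ be functions of $\sigma$, and fix $\varphi\in C^1(\bb R)$.
\begin{itemize}
\item[(i)] $\Var_tG\le CN[G]_1^2$ and $|E_{t'}G-E_tG|\le CN[G]_1|t'-t|$.
\item[(ii)] $S=\sum_i\varphi(\nabla_iU_t)\nabla_iY\nabla_iG$ satisfies
$[S]_1\le C[Y]_2[G]_2$.
\item[(iii)] $|D_{t'}(Y,G)-D_t(Y,G)|\le CN[Y]_2[G]_2|t'-t|$ and
$[(L_{t'}-L_t)G]_1\le C[G]_2|t'-t|$.
\end{itemize}
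\end{lemma}

\begin{proof}
Assertion (i) follows from (H2) and from $\nabla_tE_tG=\Cov_t(G,M)$. For
(ii), use $[U_t]_2\le C$ and the product rule
\begin{equation}
\label{prod}
\nabla_j(fg)=f\,\nabla_jg+(\nabla_jf)\,T_jg\;.
\end{equation}
In $D_t(Y,G)$, each of the $N$ rates changes by $O(|t'-t|)$, and the change of
measure is controlled by (i) and (ii). Finally, $(L_{t'}-L_t)G$ is an average,
along the segment $[t,t']$, of sums as in (ii) with $\varphi=c'$ and
$Y=(t'-t)\cdot M$.
\end{proof}

We have no useful bound on the seminorms of $(\lambda-L_t)^{-1}Y$ for small
$\lambda$. The next lemma provides a substitute.

\begin{lemma}
\label{res}
Let $\lambda\ge0$ range over a bounded set, $n\ge1$ and $E_tY=0$. There exist
$G$ and $\mathfrak e$, of mean zero under $\nu_t$, such that
$(\lambda-L_t)G=Y-\mathfrak e$ and
\[
\begin{gathered}
{[G]_2}+[\mathfrak e]_2\le C^n[Y]_2\;,\qquad \Var_tG+D_t(G)\le C\Var_tY\;,\\
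\Var_t\mathfrak e\le e^{-c_0n}\Var_tY\;,\qquad
D_t(\mathfrak e)\le e^{-c_0n}D_t(Y)\;.
\end{gathered}
\]
\end{lemma}

\begin{proof}
Let $c_j=c(\nabla_jU_t)$, $\alpha_{ij}=\|\nabla_ic_j\|_\infty$ and
$\alpha_{lij}=\|\nabla_l\nabla_ic_j\|_\infty$. As $c$ is of class $C^2$,
\[
\begin{aligned}
\alpha_{ij}&\le C\|\nabla_i\nabla_jU_t\|_\infty\;,\\
\alpha_{lij}&\le C\|\nabla_l\nabla_i\nabla_jU_t\|_\infty
+C\|\nabla_l\nabla_jU_t\|_\infty\|\nabla_i\nabla_jU_t\|_\infty\;.
\end{aligned}
\]
Hence $\sum_i\alpha_{ij}$, $\sum_j\alpha_{ij}$ and $\sum_{l,j}\alpha_{lij}$
are bounded. Suppose that $(\Lambda-L_t)f=g$. Apply $\nabla_l\nabla_i$, and
use \eqref{prod} twice. The maximum principle bounds
$\Lambda\|\nabla_l\nabla_if\|_\infty$ by
\[
\|\nabla_l\nabla_ig\|_\infty+\sum_j\big\{
\alpha_{lj}\|\nabla_i\nabla_jf\|_\infty
+\alpha_{ij}\|\nabla_l\nabla_jf\|_\infty
+\alpha_{lij}\|\nabla_jf\|_\infty\big\}\;.
\]
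Summing over $l$ gives $\Lambda[f]_2\le[g]_2+C[f]_2$. Fix $\Lambda>\lambda$ so
large that $\ms R=(\Lambda-L_t)^{-1}$ does not increase $[\,\cdot\,]_2$. Set
\[
G=\sum_{j=0}^{n-1}(\Lambda-\lambda)^j\ms R^{j+1}Y\;,\qquad
\mathfrak e=(\Lambda-\lambda)^n\ms R^nY\;.
\]
The equation and the first bound are immediate. The other bounds follow from
the spectral theorem and (H2).
\end{proof}

\begin{lemma}
\label{c2}
Under {\rm(H1)} and {\rm(H2)}, the sequence $F_N-F_N(0)$ is relatively compact
in $C^2_{\rm loc}(\bb R^k)$.
\end{lemma}

\begin{proof}
The first two derivatives are bounded, by Lemma \ref{lip}. It remains to show
that $\Var_t(Y)/N$ is equicontinuous in $t$ when $Y$ is a fixed linear
combination of the coordinates of $M$. Centre $Y$ under $\nu_t$, and apply
Lemma \ref{res} with $\lambda=0$. Then
\[
\Var_{t'}Y=D_{t'}(Y,G)+\Cov_{t'}\big(Y,(L_{t'}-L_t)G\big)
+\Cov_{t'}(Y,\mathfrak e)\;.
\]
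By Lemma \ref{lip}, the first two terms add up to $D_t(Y,G)+O(NC^n|t'-t|)$.
The last one is bounded by
$C(ND_{t'}(\mathfrak e))^{1/2}\le CN(e^{-c_0n}+C^n|t'-t|)^{1/2}$. Compare with
the case $t'=t$, choose $n$ large, and then $|t'-t|$ small.
\end{proof}

Call a sequence of functions $G=G_N$ \emph{regular} if $[G]_2\le N^{o(1)}$.
In the sequel, Lemma \ref{res} is applied with
$n=\lfloor\sqrt{\log N}\rfloor$. Thus $G$ and $\mathfrak e$ are regular
whenever $Y$ is, and the factors $e^{-c_0n}$ vanish in the limit.

\begin{lemma}
\label{clt}
Let $t=t_N$ be bounded. Let $Y$ be regular, with $E_tY=0$ and
$\Var_t(Y)/N\to v$. Then, under $\nu_t$, $Y/\sqrt N$ converges in law to a
centred Gaussian variable of variance $v$.
\end{lemma}

\begin{proof}
We follow Stein's method. Take $G$ from Lemma \ref{res} with $\lambda=0$. By
Lemma \ref{lip}, $\Gamma_t(G,Y)/N$ has variance at most $N^{-1+o(1)}$. Its
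mean is $N^{-1}\Cov_t(Y-\mathfrak e,Y)\to v$. Let
$\varphi_N(u)=E_te^{iuY/\sqrt N}$. Locally uniformly in $u$,
\[
\begin{aligned}
\varphi_N'(u)&=\frac i{\sqrt N}\,D_t\big(G,e^{iuY/\sqrt N}\big)+o(1)\\
&=-\frac uN\,E_t\big[\Gamma_t(G,Y)\,e^{iuY/\sqrt N}\big]+o(1)
=-uv\,\varphi_N(u)+o(1)\;.
\end{aligned}
\]
Hence $\varphi_N(u)\to e^{-vu^2/2}$.
\end{proof}

\subsection*{Decomposition of the Gibbs measure}

Completing the square gives
\begin{equation}
\label{hs}
e^{-NF_N(t)}\,\nu_t(\sigma)\;=\;Z_N\,\mu_N(\sigma)\,
e^{-N|t-M(\sigma)/N|^2/2}\;.
\end{equation}
Define the measure
$\mb m(dt,\sigma)=(N/2\pi)^{k/2}e^{-NF_N(t)}\nu_t(\sigma)\,dt$ on
$\bb R^k\times\{-1,1\}^N$. Its second marginal is $Z_N\mu_N$. Given $\sigma$,
the variable $t$ is Gaussian, with mean $M/N$ and covariance $I/N$. We work
with the unnormalised forms
\[
\|f\|^2=Z_NE_{\mu_N}[f^2]=\int f^2\,d\mb m\;,\qquad
\ms D(f)=Z_NE_{\mu_N}\Gamma(f)=\int\Gamma(f)\,d\mb m\;.
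\]
Let $\bar f(t)=E_tf$, and define $\widehat f\colon\ms X\to\bb R$ by
$\widehat f(x)=\bar f(x_N)$. By \eqref{hs},
$\nu_t\le e^{NF_N(t)}Z_N\mu_N$. Together with (H2) and
$\nabla\bar f=\Cov_t(f,M)$, this yields the pointwise bound
\begin{equation}
\label{pt}
D_t(f)+\Var_tf+\frac1N|\nabla\bar f(t)|^2\;\le\;C\,e^{NF_N(t)}\,\ms D(f)\;.
\end{equation}
In particular, if $t$ and $t'$ are joined by a path of bounded length
contained in $\{F\le E\}$, then
\begin{equation}
\label{path}
|\bar f(t')-\bar f(t)|^2\;\le\;e^{NE+o(N)}\,\ms D(f)\;.
\end{equation}

\begin{lemma}
\label{mass}
Fix $\delta>0$. There is a partition $(\ms O_x)_{x\in\ms X}$ of
$\ms O=\{|t|\le K+1\}$ with the following properties. The set $\ms O_x$ is a
neighbourhood of $x$, $\mb m(t\in\ms O_x)=(1+o(1))p_N(x)$, and this mass
concentrates at $x$. For large $N$ and all $f$,
\begin{equation}
\label{m1}
\sum_{x\in\ms X}\int_{t\in\ms O_x}\big(f-\widehat f(x)\big)^2\,d\mb m
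\;\le\;e^{\delta N}\,\ms D(f)\;.
\end{equation}
In particular, if $e^{\delta N}\ms D(f)$ is negligible with respect to one of
$\|f\|^2$, $\|\widehat f\|_p^2$, then $\|f\|/\|\widehat f\|_p\to1$.
\end{lemma}

\begin{proof}
Fix $t_0\in\ms O$. If $t_0\in\ms X$, let $x=t_0$. Otherwise, let $x$ minimise
$F$ on the component of $\{F<F(t_0)+\delta/4\}$ which contains $t_0$. Then
$x\in\ms X$ and $F(x)<F(t_0)$. Every $t$ in a small ball around $t_0$ is joined
to $x$ by a path of bounded length in $\{F\le F(t)+\delta/2\}$. If $t_0\neq x$,
we may assume that $F\ge F(x)+c_0$ on this ball.

Extract a finite cover, and assign each point to one ball containing it,
giving priority to the balls centred at the minima. This defines the
partition. Its masses are given by Laplace's method, and \eqref{m1} follows
from \eqref{pt} and \eqref{path}. For the last assertion, note that, given any
$\sigma$, the probability that $t\notin\ms O$ is exponentially small.
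\end{proof}

\section{The reaction coordinate}
\label{sec4}

Fix $z\in\ms S$ and let $H=\nabla^2F(z)$. A subscript $*$ refers to $t=z_N$.
Since $z_N$ is critical, $y=(M-Nz_N)/\sqrt N$ is centred under $\nu_*$.

\begin{lemma}
\label{root}
For large $N$, the number $\lambda_N(z)$ is well defined, and
$c_0\le\lambda_N(z)\le C$.
\end{lemma}

\begin{proof}
Let $\varsigma$ be the matrix-valued spectral measure of $y$ for $-L_*$. Then
\begin{equation}
\label{chi2}
\chi_N(\lambda)=\int\frac r{r+\lambda}\,\varsigma(dr)
=D_*\big(y,(\lambda-L_*)^{-1}y\big)\;.
\end{equation}
The largest eigenvalue of this matrix is continuous and strictly decreasing
in $\lambda$. Its value at $0$ converges to a number larger than $1$, because
$\chi_N(0)\to I-H$. By (H2), $\chi_N(\lambda)\ge c_0(c_0+\lambda)^{-1}\chi_N(0)$.
On the other hand, $\chi_N(\lambda)\le D_*(y)/\lambda\le(C/\lambda)I$.
\end{proof}

Let $w_N$ be a unit vector with $\chi_N(\lambda_N)w_N=w_N$. Apply Lemma
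\ref{res} at $t=z_N$, with $\lambda=\lambda_N$ and $Y=\sqrt N\,w_N\cdot y$. The
\emph{reaction coordinate} is $\xi=G/\sqrt N$. It solves
\begin{equation}
\label{xi}
L_*\xi\;=\;\lambda_N\,\xi-w_N\cdot y+\mathfrak e/\sqrt N\;.
\end{equation}

It suffices to prove the estimates of the next section along a subsequence of
an arbitrary subsequence. We may therefore assume that
\[
\lambda_N\to\lambda\;,\quad w_N\to w\;,\quad\Cov_*(y,\xi)\to\ell\;,\quad
\Var_*\xi\to v\;,\quad D_*(\xi)\to q\;.
\]
By \eqref{chi2} and \eqref{xi},
\begin{equation}
\label{dyx}
D_*(y,\xi)\;=\;\chi_N(\lambda_N)\,w_N+o(1)\;\longrightarrow\;w\;.
\end{equation}
By Schwarz's inequality, this forces $q>0$. Testing \eqref{xi} against $y$ and
against $\xi$ gives
\begin{equation}
\label{alg}
\lambda\,\ell=-Hw\;,\qquad\lambda v+q=\ell\cdot w\;.
\end{equation}
Hence $b:=-w\cdot Hw=\lambda\,\ell\cdot w$ is positive, and $\pm w$ point into
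the two sides of $\{F<F(z)\}$. We label $x^\pm(z)$ accordingly. Write
$s\in\bb R^k$ as $s=s'+rw$, with $\ell\cdot s'=0$. By \eqref{alg},
$s\cdot Hs=s'\cdot Hs'-br^2$. As $H$ has index $1$, it is positive definite on
the hyperplane $\ell^\perp$.

We examine the fields $t=t(s)=z_N+s/\sqrt N$. Let
\[
\varrho_N(s)=e^{-N[F_N(t(s))-F_N(z_N)]}\;.
\]
By Lemma \ref{c2}, $\varrho_N(s)\to e^{-s\cdot Hs/2}$ locally uniformly, and
the exponential moments of $y$ under $\nu_*$ are bounded. The density of
$\nu_{t(s)}$ with respect to $\nu_*$ is proportional to $e^{s\cdot y}$. Apply
Lemma \ref{clt} to the linear combinations of $y$ and $\xi$. It follows that,
under $\nu_{t(s)}$ and locally uniformly in $s$, $\xi$ converges in law to a
Gaussian variable $\xi_s$ of mean $\ell\cdot s$ and variance $v$.

Let $\alpha=\lambda/q$, and let $\Phi$ be the distribution function of the
centred Gaussian law of variance $1/\alpha$. Thus
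\begin{equation}
\label{ode}
q\,\Phi''(\xi)+\lambda\,\xi\,\Phi'(\xi)=0\;.
\end{equation}
By \eqref{alg} and a Gaussian integration,
\begin{align}
\label{g1}
e^{-s\cdot Hs/2}\,E\,\Phi'(\xi_s)&=\frac{\lambda}{\sqrt{2\pi b}}\,
e^{-s'\cdot Hs'/2}\;,\\
\label{g2}
e^{-s\cdot Hs/2}\,q\,E\,\Phi'(\xi_s)^2&=\frac{\lambda}{2\pi\sqrt{1+2\alpha v}}\,
\exp\Big\{-\frac{s'\cdot Hs'}2-\frac{br^2}{2(1+2\alpha v)}\Big\}\;.
\end{align}
Normalise the Lebesgue measure $ds'$ on $\ell^\perp$ so that
$ds'\,dr=(2\pi)^{-k/2}ds$. Then
$\int e^{-s'\cdot Hs'/2}ds'=(b/2\pi)^{1/2}|\det H|^{-1/2}$. Therefore, the
integral of \eqref{g1} with respect to $ds'$, and that of \eqref{g2} with
respect to $ds'\,dr$, are both equal to
\[
\kappa\;:=\;\frac\lambda{2\pi\sqrt{|\det H|}}
\;=\;\lim_{N\to\infty}e^{NF_N(z_N)}\kappa_N(z)\;.
\]

Fix a smooth function $\psi_0\colon\bb R\to[0,1]$, equal to $0$ on
$(-\infty,-1]$ and to $1$ on $[1,\infty)$. We claim that
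\begin{equation}
\label{tail}
e^{-s\cdot Hs/2}\Big\{E\,\Phi'(\xi_s)^2+\mb 1_{\{|\ell\cdot s|\le2\}}
+E\big[\Phi(\xi_s)-\psi_0(\ell\cdot s)\big]^2\Big\}\le Ce^{-c_0|s|^2}\;.
\end{equation}
Only the last term requires an argument, and by symmetry we may take
$\ell\cdot s>2$. On $\{\xi_s\ge0\}$ we have $1-\Phi\le C\Phi'$. Moreover,
$P[\xi_s<0]\le e^{-(\ell\cdot s)^2/2v}\le C\,E\,\Phi'(\xi_s)^2$, because
$1/(2v)\ge\alpha/(1+2\alpha v)$. Hence \eqref{tail} follows from \eqref{g2}.

\begin{lemma}
\label{key}
Let $t=t(s)$. Locally uniformly in $s$,
\[
E_t\big[\big(L_t\Phi(\xi)-\Phi'(\xi)\,w\cdot(s-y)\big)^2\big]\to0\;,\qquad
D_t(\Phi(\xi))\to q\,E\,\Phi'(\xi_s)^2\;.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lip}, $\Gamma_t(\xi)\to q$ in $L^2(\nu_t)$. As
$[\xi]_1\le N^{-1/2+o(1)}$, Taylor's formula gives, uniformly in $\sigma$,
\[
\begin{gathered}
\Gamma_t(\Phi(\xi))=\Phi'(\xi)^2\,\Gamma_t(\xi)+o(1)\;,\\
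L_t\Phi(\xi)=\Phi'(\xi)\,L_t\xi+\Phi''(\xi)\,\Gamma_t(\xi)+o(1)\;.
\end{gathered}
\]
This proves the second assertion. For the first one, expand the rates:
\[
(L_t-L_*)\,\xi=\frac1N\sum_ic'(\nabla_iU_*)\,(s\cdot\nabla_iM)\,\nabla_iG
+o(1)\;.
\]
By Lemma \ref{lip}, the sum may be replaced, in $L^2(\nu_t)$, by its mean under
$\nu_*$. The relation $c(r)=e^rc(-r)$ implies $c'(r)+e^rc'(-r)=c(r)$. Pairing
$\sigma$ with $\sigma^i$ thus shows that this mean is $s\cdot D_*(y,\xi)$,
which converges to $s\cdot w$ by \eqref{dyx}.

On the segment $[z_N,t]$, Lemma \ref{lip} gives
$\Var_{t'}\mathfrak e\le CD_*(\mathfrak e)+N^{1/2+o(1)}=o(N)$. Integrating
$\Cov_{t'}(\mathfrak e,M)$ along this segment yields
$E_t\mathfrak e=o(\sqrt N)$. Hence, by \eqref{xi},
\[
L_t\xi=\lambda_N\xi+w\cdot(s-y)+o(1)\quad\text{in }L^2(\nu_t)\;.
\]
Since $\xi\Phi'(\xi)$ is bounded, \eqref{ode} completes the proof.
\end{proof}

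By \eqref{hs}, $\varrho_N(s)\,\nu_{t(s)}(\sigma)$ depends on $s$ only through
the factor $e^{-|s-y|^2/2}$. Lemma \ref{key} has therefore the following
consequence. If $g=g_N$ is bounded in $L^2(\nu_{t(s)})$, locally uniformly in
$s$, then
\begin{equation}
\label{flux}
\varrho_N(s)\,D_{t(s)}\big(g,\Phi(\xi)\big)\;=\;
w\cdot\nabla_s\Big\{\varrho_N(s)\,E_{t(s)}\big[g\,\Phi'(\xi)\big]\Big\}+o(1)\;,
\end{equation}
locally uniformly in $s$.

Finally, the rates of $\ms L_N$ and of $L_t$ differ by
$O(|M/N-t|+1/N)$. This is $O(N^{-1/2})$ in $L^2(\nu_{t(s)})$, while
$\Gamma_t(\Phi(\xi))\le N^{o(1)}$. Thus, by Schwarz's inequality, if $D_t(g)$ is
bounded,
\begin{equation}
\label{swap}
E_t\Gamma(g,\Phi(\xi))=D_t(g,\Phi(\xi))+o(1)\;,\qquad
E_t\Gamma(\Phi(\xi))=D_t(\Phi(\xi))+o(1)\;.
\end{equation}

\section{The Dirichlet form}
\label{sec5}

We show in this section that $\ms D$ and $\bb D$ agree up to a factor
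$1+o(1)$, at all time-scales at once.

\begin{proposition}
\label{low}
Uniformly over all functions $f$, $\;\bb D(\widehat f)\le(1+o(1))\,\ms D(f)$.
\end{proposition}

\begin{proof}
Consider a sequence $f=f_N$ with $\ms D(f)=1$. Fix $z\in\ms S$, and let
\[
g=e^{-NF_N(z_N)/2}\,\big(f-\bar f(z_N)\big)\;,\qquad
g^\pm=\widehat g(x^\pm(z))\;.
\]
By \eqref{pt}, at $t=t(s)$,
\begin{equation}
\label{gb}
D_t(g)+\Var_tg+\big|\nabla_s\,\bar g(t(s))\big|^2\;\le\;C/\varrho_N(s)\;.
\end{equation}
As $\bar g(z_N)=0$, \eqref{flux} and \eqref{swap} apply to $g$.

\smallskip\noindent{\bf Step 1: the two ends.}
Fix $R$, and let $|s'|\le R$. By the convergence in $C^2$, there is $r_0>0$
such that $1/\varrho_N(s'+rw)\le C_Re^{-c_0r^2}$ for $|r|\le r_0\sqrt N$. If
$r_0$ is small, the points $z\pm r_0w$ are joined to $x^\pm(z)$ by paths in
$\{F\le F(z)-c_0\}$. Integrate \eqref{gb} along the ray, and apply \eqref{path}
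to the rest of the way. For $R'\ge1$, we obtain
\begin{equation}
\label{ends}
\limsup_{N\to\infty}\sup_{|s'|\le R}\big|\bar g(t(s'\pm R'w))-g^\pm\big|
\;\le\;C_R\,e^{-c_0R'^2}\;.
\end{equation}
In particular, $g^\pm$ are bounded, and we may assume that $g^+-g^-\to A$.
Then $\kappa_N(z)(\Delta_z\widehat f)^2\to\kappa A^2$.

\smallskip\noindent{\bf Step 2: the flux.}
Integrate \eqref{flux} over the cylinder
$\ms C=\{|s'|\le R,\ |r|\le R'\}$ with respect to $ds'\,dr$. Only the two faces
$r=\pm R'$ contribute. On them, write
\[
\varrho_NE_t[g\,\Phi'(\xi)]
=\bar g(t)\,\varrho_NE_t\Phi'(\xi)+\varrho_N\Cov_t(g,\Phi'(\xi))\;.
\]
By \eqref{gb}, the last term is at most $C(\varrho_NE_t\Phi'(\xi)^2)^{1/2}$ in
absolute value. By \eqref{g2}, this vanishes as $N\to\infty$ and then
$R'\to\infty$. In the same limit, \eqref{g1} and \eqref{ends} give
\[
\int_{\ms C}\varrho_N\,D_t(g,\Phi(\xi))\,ds'\,dr\;\longrightarrow\;
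\kappa_R\,A\;.
\]
Here $\kappa_R$ is the integral of \eqref{g1} over $|s'|\le R$, and
$\kappa_R\to\kappa$ as $R\to\infty$.

\smallskip\noindent{\bf Step 3: conclusion.}
The part of $\ms D(f)=\int\Gamma(f)\,d\mb m$ carried by $t(\ms C)$ equals
$\int_{\ms C}\varrho_NE_t\Gamma(g)\,ds'\,dr$. Use the inequality
\[
\Gamma(g)\;\ge\;2A\,\Gamma(g,\Phi(\xi))-A^2\,\Gamma(\Phi(\xi))\;.
\]
By \eqref{swap}, Step 2, Lemma \ref{key} and \eqref{g2}, this part is at least
$(2\kappa_R-\kappa)A^2$ in the limit $N\to\infty$, $R'\to\infty$. For large
$N$, the sets $t(\ms C)$ attached to distinct saddles are disjoint. Sum over
the saddles and let $R\to\infty$, to conclude that
$\limsup_N\bb D(\widehat f)\le1$.
\end{proof}

\begin{proposition}
\label{up}
Fix $\epsilon>0$. For large $N$, there is a linear map $u\mapsto f_u$, from
functions on $\ms X$ to functions on $\{-1,1\}^N$, such that
\[
\ms D(f_u)\le(1+\epsilon)\,\bb D(u)\;,\qquad
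\|\widehat{f_u}-u\|_p^2\le e^{\epsilon N}\,\bb D(u)\;.
\]
\end{proposition}

\begin{proof}
\noindent{\bf Step 1: separation of the levels.}
Call $E$ a \emph{level} if $\ms S_E=\ms S\cap\{F=E\}$ is non-empty. Partition
$\ms X$ according to the components of $\{F<E\}$, the minima with $F\ge E$
forming singletons. At the lowest level all the blocks are singletons. By the
Morse lemma, the next partition is obtained by merging the blocks of $x^+(z)$
and $x^-(z)$, $z\in\ms S_E$. After the highest level, a single block remains.

Distinguish one block of level $E$ inside each block of the next partition.
Let $\ms U_E$ be the space of functions which are constant on the blocks of
level $E$ and vanish on the distinguished ones. Every $u$ can be written
uniquely as a constant plus $\sum_Eu_E$, with $u_E\in\ms U_E$. Let
\[
\bb D^*(u)=\sum_E\sum_{z\in\ms S_E}\kappa_N(z)\,(\Delta_zu_E)^2\;.
\]
By construction, $\|u_E\|_\infty^2\le C\sum_{z\in\ms S_E}(\Delta_zu_E)^2$, so
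that
\begin{equation}
\label{lev}
e^{-NE}\,\|u_E\|_\infty^2\;\le\;e^{o(N)}\,\bb D^*(u)\;.
\end{equation}
If $z\in\ms S_E$, then $\Delta_zu_{E'}=0$ for $E'>E$. For $E'<E$, \eqref{lev}
gives $\kappa_N(z)\|u_{E'}\|^2_\infty=o(\bb D^*(u))$. Hence
$\bb D(u)=(1+o(1))\bb D^*(u)$, uniformly in $u$.

\smallskip\noindent{\bf Step 2: the test function.}
Fix $\delta>0$ such that $F$ has no critical value in $(E,E+\delta]$ for any
level $E$. Then fix a small $r_1>0$, and denote by $B_z$, $B_z'$ the balls of
radii $r_1$, $2r_1$ around a saddle $z$. We take the closures of the balls
$B'_z$ to be disjoint, to contain no other critical point, and to lie in
$\{|F-F(z)|<\delta/2\}$.

Fix a level $E$. Extend $u_E$ as a constant to each component of $\{F<E\}$. By
the Morse lemma, it extends further to a locally constant function on
$\{F\le E\}\setminus\ms S_E$, which vanishes at the minima of height $E$. Let
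$\psi^\circ$ be a smooth function, linear in $u_E$, independent of $N$ and
supported in $\{F<E+\delta\}$. We require it to be locally constant, and equal
to this extension, near the compact set
$\ms K_E=\{F\le E\}\setminus\bigcup_{z\in\ms S_E}B_z$.

Let $\vartheta\colon\bb R^k\to[0,1]$ be smooth, equal to $1$ on the unit ball
and to $0$ outside the ball of radius $2$. For $z\in\ms S_E$, use the notation
of Section \ref{sec4}, with $s=\sqrt N(t-z_N)$. Fix a large $R$, and let
\[
\Psi_z(t,\sigma)=u_E(x^-(z))+\Delta_zu_E\,\big\{\vartheta(s/R)\,
\Phi(\xi(\sigma))+[1-\vartheta(s/R)]\,\psi_0(\ell\cdot s)\big\}\;.
\]
With $\vartheta_z(t)=\vartheta((t-z)/r_1)$, set
\[
\Psi_E=\sum_{z\in\ms S_E}\vartheta_z\,\Psi_z
+\Big(1-\sum_{z\in\ms S_E}\vartheta_z\Big)\psi^\circ\;.
\]
Recall that $H$ is positive definite on $\ell^\perp$. If $r_1$ is small, the set
$\ms K_E\cap B_z'$ stays away from the hyperplane $z+\ell^\perp$, and
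$\Psi_z=\psi^\circ$ near it for large $N$. Thus $\Psi_E$ is locally constant
on a fixed neighbourhood of $\ms K_E$. Outside the balls $B_z$,
$z\in\ms S_E$, it can therefore vary only in a compact subset of
$\{F\ge E+c_0\}$.

Let $\Psi$ be the sum of the constant part of $u$ and of the functions
$\Psi_E$. It equals $u(x)$ near each $x\in\ms X$. On $B_z$, it differs from
$\Psi_z$ by a constant. Define $f_u(\sigma)$ as the conditional expectation of
$\Psi$ given $\sigma$, under $\mb m$.

\smallskip\noindent{\bf Step 3: the energy.}
Flipping the $i$-th spin translates the conditional law of $t$ by
$\nabla_iM/N$. By Jensen's inequality, $\ms D(f_u)\le\int\ms G\,d\mb m$, where
\[
\ms G(t,\sigma)=\frac12\sum_ic(\nabla_i\log\mu_N)\,
\big[\Psi(t+\nabla_iM/N,\sigma^i)-\Psi(t,\sigma)\big]^2\;.
\]
This translation moves $s$ by $O(N^{-1/2})$. Fix $z\in\ms S_E$, and consider
three regions of $B_z$.

If $|s|\le R-1$, then $\ms G=(\Delta_zu_E)^2\,\Gamma(\Phi(\xi))$. By
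\eqref{swap}, Lemma \ref{key} and \eqref{g2}, this region contributes at most
$(1+o(1))\kappa_N(z)(\Delta_zu_E)^2$.

If $R-1<|s|\le2R+1$, then
\[
\ms G\le C(\Delta_zu_E)^2\Big\{\Gamma(\Phi(\xi))+\mb 1_{\{|\ell\cdot s|\le2\}}
+\big[\Phi(\xi)-\psi_0(\ell\cdot s)\big]^2\Big\}\;.
\]
By \eqref{tail}, this region contributes at most
$(Ce^{-c_0R^2}+o(1))\kappa_N(z)(\Delta_zu_E)^2$.

In the rest of $B_z$, $\ms G\le C(\Delta_zu_E)^2\mb 1_{\{|\ell\cdot s|\le2\}}$.
On this slab $\varrho_N(s)\le Ce^{-c_0|s|^2}$, provided $r_1$ is small. The
same bound follows.

Outside the balls $B_z$, the contribution of $\Psi_E$ is at most
$e^{-N(E+c_0)+o(N)}\|u_E\|^2_\infty$, which is $o(\bb D^*(u))$ by \eqref{lev}.
Choosing $R$ large proves the first assertion.

\smallskip\noindent{\bf Step 4: the values at the minima.}
Apply the Gaussian Poincar\'e inequality conditionally on $\sigma$. By the
bounds of Step 3,
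\[
\int(f_u-\Psi)^2\,d\mb m\;\le\;\frac1N\int|\nabla_t\Psi|^2\,d\mb m
\;\le\;C\,\bb D(u)\;.
\]
We have $\Psi=u(x)$ on a neighbourhood of $x$ whose mass is $(1+o(1))p_N(x)$.
Comparing with \eqref{m1}, taken with $\epsilon/2$ in place of $\delta$, yields
the second assertion.
\end{proof}

\section{Proofs of Theorems \ref{mt1} and \ref{mt2}}
\label{sec6}

\subsection*{Proof of Theorem \ref{mt1}}

Fix $\delta>0$ so small that $\widehat\gamma_{|\ms X|}\le e^{-3\delta N}$ for
large $N$, and let $2\le j\le|\ms X|$. Fix $\epsilon<\delta$. Let $u$ belong to
the span of the first $j$ eigenvectors of the reduced chain. By Proposition
\ref{up} and Lemma \ref{mass}, $\|f_u\|=(1+o(1))\|u\|_p$ and
$\ms D(f_u)\le(1+\epsilon)\widehat\gamma_j\|u\|_p^2$. The min-max principle
gives $\limsup_N\gamma_j/\widehat\gamma_j\le1+\epsilon$.

Conversely, consider the span of the eigenfunctions of $-\ms L_N$ whose
eigenvalues are at most $e^{-2\delta N}$. On this space,
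$\|\widehat f\|_p=(1+o(1))\|f\|$ by Lemma \ref{mass}, so that
$f\mapsto\widehat f$ is injective. Its dimension is thus at most $|\ms X|$,
that is, $\gamma_{|\ms X|+1}>e^{-2\delta N}$. By the first part of the proof,
it contains the first $j$ eigenfunctions. Proposition \ref{low} and the min-max
principle then yield $\widehat\gamma_j\le(1+o(1))\gamma_j$. As $\epsilon$ and
$\delta$ are arbitrarily small, the theorem is proved. \qed

\subsection*{Proof of Theorem \ref{mt2}}

Fix $\delta>0$ with $\theta_N\ge e^{2\delta N}$ for large $N$. Consider a
sequence $f$ such that $\|f\|=1$ and $\theta_N\ms D(f)\le C$. By Lemma
\ref{mass}, $\|\widehat f\|_p\to1$. Moreover, the law of $t$ under $f^2\mb m$
is weakly close to $\sum_xp_N(x)\widehat f(x)^2\delta_x$. Since $t-M/N$ is
Gaussian with covariance $I/N$, the same holds for the law of $M/N$.

Suppose that $\omega_N\to\omega$, with $\theta_N\ms I_N(\omega_N)$ bounded along
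a subsequence. The infimum defining $\ms I_N(\omega_N)$ is attained at some
$f\ge0$, which we normalise by $\|f\|=1$. By the previous paragraph,
$\omega_N'=p_N\widehat f^{\,2}/\|\widehat f\|_p^2$ converges to $\omega$. By
Proposition \ref{low}, $\bb I_N(\omega'_N)\le(1+o(1))\ms I_N(\omega_N)$.

Suppose now that $\omega_N'\to\omega$, with $\theta_N\bb I_N(\omega'_N)$ bounded
along a subsequence. Let $u=\sqrt{\omega'_N/p_N}$, and take $f_u$ from
Proposition \ref{up} with $\epsilon<\delta$. Then
$\|\widehat{f_u}-u\|_p\to0$ and $\|f_u\|\to1$. The law $\omega_N$ of $M/N$ under
the probability measure proportional to $f_u^2\mu_N$ thus converges to
$\omega$. Since $\ms D(|f_u|)\le\ms D(f_u)$, we have
$\ms I_N(\omega_N)\le(1+\epsilon+o(1))\bb I_N(\omega'_N)$.

As $\epsilon$ is arbitrary, these two comparisons identify both the
$\Gamma$-liminf and the $\Gamma$-limsup. \qed

\appendix

\section{The examples}

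We prove here Theorem \ref{mt3}. Condition (H1) is clear in the three cases,
and $F_N$ is even. We check (H2). We then show that the limit of $F_N-F_N(0)$
along any subsequence, still denoted by $F$, has exactly three critical
points, all non-degenerate. By Lemma \ref{c2}, this is enough to apply Theorem
\ref{mt1}. The reduced chain has two states, and
$\widehat\gamma_2=2\kappa_N(0)/p_N$ is the stated expression for $\gamma_2$.

Throughout the appendix, $\theta=\sqrt B\,t$ is the external field and $m(t)$
is the limit of $E_t[N^{-1}\sum_i\sigma_i]$. Thus $F'(t)=t-\sqrt B\,m(t)$.

\subsection*{Random regular graphs}

Let $A$ be the adjacency matrix. With high probability, its non-trivial
eigenvalues are at most $2\sqrt{d-1}+o(1)$ in absolute value \cite{fr}, and the
number of cycles of any given length is $o(N)$ \cite{bo}. Fix a sequence of
graphs with these two properties. The matrix of $U$ is
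$J=\beta(A-(d/N)\mb 1\mb 1^T)$. As $4\beta\sqrt{d-1}<1$, (G1) applies to $J$
and to its principal submatrices. In particular, (H2) holds.

Fix $t$, and set $h=\theta-Bm(t)=\sqrt B\,F'(t)$. Let $\nu^{(j)}$ be the Gibbs
measure obtained from $\nu_t$ by deleting the spin $j$. Call $j$ \emph{good} if
the ball of radius $r_N$ around it is a tree. We let $r_N\to\infty$ so slowly
that the proportion of good vertices tends to $1$.

\smallskip\noindent{\bf Step 1: decorrelation.}
We claim that, under $\nu^{(j)}$, the $d$ neighbours of a good vertex $j$ are
asymptotically independent. Let $P_r$ be the Glauber semigroup of $\nu^{(j)}$,
and $D^{(j)}$ its Dirichlet form. By \eqref{prod} and the maximum principle (see
\cite[Chapter I]{lig}),
\[
\|\nabla_lP_rg\|_\infty\le\sum_i(e^{rQ})_{li}\,\|\nabla_ig\|_\infty\;,\qquad
Q=C\,\big(A^{(j)}+I+N^{-1}\mb 1\mb 1^T\big)\;,
\]
where $A^{(j)}$ is the adjacency matrix of the graph without $j$. In that graph,
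the neighbours of $j$ are at distance at least $r_N$ from each other. The
corresponding entries of $e^{2rQ}$ thus vanish as $N\to\infty$, uniformly for
bounded $r$.

Let $g$, $g'$ be bounded functions of disjoint sets of neighbours. Then
\[
\Cov(g,g')=2\int_0^TD^{(j)}(P_rg,P_rg')\,dr+\Cov(P_Tg,P_Tg')\;.
\]
The integral vanishes as $N\to\infty$, and the last term is $O(e^{-c_0T})$ by
(G1). This proves the claim.

\smallskip\noindent{\bf Step 2: the cavity equations.}
For $i\sim j$, let $\tanh\eta_{ij}$ be the mean of $\sigma_i$ under
$\nu^{(j)}$. The numbers $\eta_{ij}$ are bounded. The measure $\nu_t$ is
proportional to
\[
\nu^{(j)}\,\exp\Big\{\sigma_j\Big(\theta+\beta\sum_{i\sim j}\sigma_i
-\frac BN\sum_{l\neq j}\sigma_l\Big)\Big\}\;.
\]
The exponential factor is bounded above and below, so that
$N^{-1}\sum_l\sigma_l$ concentrates at $m(t)$ under $\nu^{(j)}$, as it does
under $\nu_t$. By Step 1, the marginal of $\nu_t$ on a good vertex $j$ and its
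neighbours is asymptotically proportional to
\[
\exp\Big\{h\sigma_j+\sum_{i\sim j}(\beta\sigma_i\sigma_j+\eta_{ij}\sigma_i)
\Big\}\;.
\]
Let $u_{ij}=\phi(\eta_{ij})$ and $h_j=h+\sum_{i\sim j}u_{ij}$. If $i\sim j$ are
both good, compute the marginal of $(\sigma_i,\sigma_j)$ from both ends of the
edge. This gives
\begin{equation}
\label{bp}
\eta_{ij}=h_i-u_{ji}+o(1)\;,\qquad E_t\sigma_j=\tanh h_j+o(1)\;.
\end{equation}

\smallskip\noindent{\bf Step 3: homogeneity.}
Let $s_h$ be the standard deviation of $h_j$ over the vertices. Let $\bar u$
and $s_u$ be the mean and the standard deviation of $u_{ij}$ over the oriented
edges. The function $\phi$ is Lipschitz with constant $\tau=\tanh\beta$. By
\eqref{bp}, $s_u\le\tau(s_h+s_u)+o(1)$.

Write $u_{ij}=\phi(h_i-\bar u)+\epsilon_{ij}$. For good edges,
$|\epsilon_{ij}|\le\tau|u_{ji}-\bar u|+o(1)$. Sum over $i\sim j$ and use the
bound on the spectrum of $A$, to get
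\[
s_h\;\le\;2\sqrt{d-1}\,\tau\,s_h+d\,\tau\,s_u+o(1)\;.
\]
In our range of parameters, $2\sqrt{d-1}\,\tau<1/2$ and
$d\tau^2/(1-\tau)<1/2$. Hence $s_h$ and $s_u$ vanish in the limit. By
\eqref{bp}, there is a number $\eta=\eta(t)$ such that
\[
m(t)=X(\eta)\;,\qquad\sqrt B\,F'(t)=h=\eta-(d-1)\phi(\eta)\;.
\]

\smallskip\noindent{\bf Step 4: the landscape.}
The function $X$ is an increasing diffeomorphism onto $(-1,1)$, and $m$ is
non-decreasing and of class $C^1$. The same is thus true of $\eta(t)$.
Differentiating the identity
\[
\sqrt B\,t=\eta-(d-1)\phi(\eta)+BX(\eta)
\]
shows that $\eta'>0$, and the identity itself shows that $\eta(t)$ is onto
$\bb R$.

The function $\phi$ is odd, bounded and strictly concave on $(0,\infty)$, and
$(d-1)\phi'(0)>1$. Hence $\eta-(d-1)\phi(\eta)$ has exactly three zeros $0$,
$\pm\eta_*$, all simple. Thus $F$ has three critical points, all
non-degenerate. Finally, $dF=h\,dh/B+h\,dX$, and $h$ vanishes at $0$ and at
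$\eta_*$. This gives \eqref{bethe}.

\subsection*{Perturbations of the Curie--Weiss model}

In case (b), the matrix $J=W-(B/N)\mb 1\mb 1^T$ has norm at most
$\delta=\delta(B)<1/8$, and (H2) follows from (G1). We use the decomposition of
\cite{bb}. Let $J'=J+2\delta I$. Given $\sigma$ with law $\nu_t$, let $Y$ be
Gaussian with mean $J'\sigma$ and covariance $J'$. Then $E|Y|^2\le C\delta N$.

Given $Y$, the spins are independent, with means $\tanh(\theta+Y_i)$. The
density of $Y$ is proportional to
$e^{-\langle Y,J'^{-1}Y\rangle/2}\prod_i\cosh(\theta+Y_i)$. It is uniformly
log-concave with constant $(3\delta)^{-1}-1$, so that
$\sum_i\tanh(\theta+Y_i)$ has variance at most $C\delta N$. Therefore,
uniformly in $t$,
\[
\frac1NE_t\sum_i\sigma_i=\tanh\theta+O(\sqrt\delta)\;,\qquad
\frac1N\Var_t\sum_i\sigma_i=\frac1{\cosh^2\theta}+O(\sqrt\delta)\;.
\]
Thus $F'$ is $C^1$-close to $t-\sqrt B\tanh(\sqrt B\,t)$. As $B>1$, this
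function has three zeros, all simple. The same holds for $F'$ if $\delta(B)$ is
small.

\subsection*{Lattice ferromagnets}

In case (c), the susceptibility of the background is bounded \cite{abf}, and
(H2) follows from (G2). By the GHS inequality \cite{ghs}, $F'$ is convex on
$[0,\infty)$. Moreover, $F'(0)=0$, $F''(0)<0$ and $F'(t)\to\infty$ as
$t\to\infty$. Hence $F'$ has exactly one positive zero, which is simple.

\subsection*{The mixing time}

Let $\varphi$ be the eigenfunction associated with $\gamma_2$, normalised in
$L^2(\mu_N)$. It has mean zero, and the two wells have the same weight. By
Lemma \ref{mass}, up to a global sign, $\varphi$ is close in
$L^2(\mb m/Z_N)$ to the function equal to $\pm1$ when $t$ lies in the well of
$\pm t_N$. Hence $E_{\mu_N}|\varphi|\to1$, $\max\varphi\ge1-o(1)$ and
$\min\varphi\le-1+o(1)$.

Fix a small $\delta>0$. We have $\min\mu_N\ge e^{-CN}$, and
$\gamma_3\ge e^{-o(N)}$ by Theorem \ref{mt1}. The transition probabilities
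therefore satisfy
\[
\frac{p_T(\sigma,\sigma')}{\mu_N(\sigma')}
=1+e^{-\gamma_2T}\varphi(\sigma)\varphi(\sigma')+o(1)\;,
\]
uniformly in $\sigma$, $\sigma'$ and $T\ge e^{\delta N}$. At $T=e^{\delta N}$ we
have $\gamma_2T\to0$, and the left-hand side is non-negative. This forces
$\|\varphi\|_\infty\to1$. At $T=r/\gamma_2$, $r>0$, the largest total variation
distance to $\mu_N$ is thus $e^{-r}/2+o(1)$. The formula for $t_{\rm mix}$
follows, and Theorem \ref{mt3} is proved. \qed

\end{document}
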